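# Nonlinear instability of Stokes waves of small and large amplitude

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every spectrally unstable smooth Stokes wave is nonlinearly unstable for the full gravity water wave equations. This holds at any amplitude and depth, in two and three dimensions, for localized and for periodic perturbations, and modulo slowly varying phase shifts. In particular, all sufficiently small Stokes waves are nonlinearly unstable in three dimensions. We also prove that on the global deep-water branch leading to the highest wave, all waves outside a discrete set of parameters are spectrally, hence nonlinearly, unstable.

## 1. Introduction

### Setting

An irrotational ideal fluid occupies $-h<z<\eta$, where $0<h\le\infty$. The horizontal variable is $x$ or $(x,y)$. Gravity equals $1$ and there is no surface tension. Let $\psi$ be the surface potential and $G(\eta)$ the Dirichlet–Neumann operator. In a frame moving with speed $c>0$, the pair $U=(\eta,\psi)$ solves $U_t=F(U)$, that is,
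$$
\eta_t=c\eta_x+G(\eta)\psi,\qquad
\psi_t=c\psi_x-\eta-\tfrac12|\nabla\psi|^2+\tfrac12(1+|\nabla\eta|^2)B^2. \tag{1}
$$
We use the standard notation
$$
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\quad V=\nabla\psi-B\nabla\eta,\quad W=V-ce_1,\quad a=1+B_t+W\cdot\nabla B .
$$

A *Stokes wave* is a smooth $2\pi$-periodic steady solution $\bar U(x)$. Bars denote its associated quantities, and $\bar V,\bar W$ are treated as scalars. Hopf's lemma gives
$$\bar W\ne0,\qquad \bar a>0\qquad\text{everywhere}.$$
For the first inequality apply it to the relative stream function, and for the second to the pressure, which is superharmonic.

In the good unknown (see (4) below), the linearization at $\bar U$ is
$$
L=\begin{pmatrix}-\partial_x\circ\bar W&\bar G\\-\bar a&-\bar W\partial_x\end{pmatrix}.
$$

Perturbations live on $M=M_1$ or $M=M_1\times M_2$. Here $M_1$ is $\mathbb R$ or $\mathbb R/2\pi N\mathbb Z$, and $M_2$ is $\mathbb R$ or a circle. For $\xi=(\xi_1,\ell)$ let
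$$L_\xi=e^{-i(\xi_1x+\ell y)}Le^{i(\xi_1x+\ell y)},$$
acting on functions of $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Call $\xi$ *admissible* if $|\xi_1|\le\frac12$ and the exponential is a function on $M$. Put
$$
\sigma(M)=\sup\{\operatorname{Re}\lambda:\ \lambda\text{ is an eigenvalue of }L_\xi,\ \xi\text{ admissible}\}.
$$
The wave is *spectrally unstable on $M$* if $\sigma(M)>0$.

Write $Z=(\eta,\nabla\psi)$. We measure the distance to the wave by
$$
d(U)=\inf_{\theta}\big\{\|Z-\bar Z(x+\theta)\|_{L^\infty}+\|\nabla\theta\|_{L^\infty}\big\},
$$
where $\theta$ ranges over real Lipschitz functions on the universal cover of $M$. This is a sup-norm version of the space-modulated distance of [JNRZ]. It is at most the orbital distance, which allows only constant $\theta$.

### Previous results

*Small amplitude, spectral.* The Benjamin–Feir instability was proved by Bridges–Mielke [BM] for $h>h_*\approx1.363$ and by Nguyen–Strauss [NS] for $h=\infty$. Berti–Maspero–Ventura [BMV] described its spectrum. High-frequency instabilities are treated in [BCMV], and transverse ones in [CNS, BMR]. Jiao–Rodrigues–Sun–Yang [JRSY] proved $\sigma(\mathbb R^2)>0$ for all small waves in every finite depth.

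*Nonlinear.* Chen–Su [CS] proved orbital instability of small waves in two-dimensional deep water, under periodic long-wave perturbations. With surface tension, there are the instability theorem of Rousset–Tzvetkov for solitary waves [RT1] and the invariant manifolds of Shatah–Zeng [SZ]. Jin–Liao–Lin [JLL] treat dispersive model equations.

*Large amplitude.* The results I know are numerical [Mc, BDSD], or describe eigenvalue bifurcations near special points of the branch [DP, DMP].

The introduction of [JRSY] lists three open problems for finite depth. The second is the spectral stability of large waves. The third is nonlinear instability, for which the space-modulated notion is singled out as the sharp one. We solve the third problem in all depths. We answer the second in three dimensions, up to exceptional sets.

### New results

**Theorem 1.** *Let $\bar U$ be any Stokes wave with $\sigma(M)>0$, and let $0<\mu<\sigma(M)$. Then (1) has a smooth solution $U(t)$, $t\le0$, such that*
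$$
\|U(t)-\bar U\|_{H^n(M)}\le C_ne^{\mu t}\quad\text{for all }n,\qquad d(U(0))>0 .
$$

Thus, for every $n$ and small $\delta$, the data $U(-T)$ with $T=\mu^{-1}\log(C_n/\delta)$ are $\delta$-close to $\bar U$ in $H^n(M)$. At time $T$ the solution has reached a distance that is independent of $n$ and $\delta$. We then call $\bar U$ *nonlinearly unstable on $M$*.

A *Stokes branch from depth $h_0$* is a family $(h_s,c_s,\bar U_s)$, $0\le s<s_\infty\le\infty$, of Stokes waves with the following properties.

* $\bar\eta_s$ is even and $\bar\psi_s$ is odd. The depths $h_s$ are all finite or all infinite.
* Near each parameter value, after a homeomorphic change of parameter, the family is jointly real analytic in $(s,x)$.
* It is analytic at $s=0$, with $\bar U_0=0$ and $\bar\eta_s=2s\cos x+O(s^2)$.

**Theorem 2.** *There is an at most countable set $\mathcal N\subset(0,\infty)$ with the following property. Consider a Stokes branch from a depth $h_0\in(0,\infty]\setminus\mathcal N$. In each compact parameter interval, for all but finitely many $s$, there is $\ell>0$ such that $L_{(0,\ell)}$ has a positive real eigenvalue.*

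**Corollary 3.**

1. *In every depth $0<h\le\infty$, all Stokes waves of sufficiently small nonzero amplitude are nonlinearly unstable on $\mathbb R^2$.*
2. *If $h_*<h\le\infty$, they are also nonlinearly unstable on $\mathbb R$, and on $\mathbb R/2\pi N\mathbb Z$ for all large $N$.*
3. *On the Buffoni–Dancer–Toland deep-water branch, which runs from flat water to the highest wave, all waves outside a discrete set of parameters are nonlinearly unstable on $\mathbb R^2$ and on a suitable two-dimensional torus.*

I do not prove that the exceptional sets in Theorem 2 are empty, and I give no lower bound for the growth rate.

### Method

Theorem 1 starts from the orbital instability principle of Meyries–Rademacher–Siero [MRS], which refines an argument of Henry. No spectral gap is needed if one perturbs along an approximate eigenvector near the top of the spectrum, because quadratic errors then have a larger exponent than the linear semigroup.

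Their argument needs a time-one map that is smooth on a fixed Banach space, which is not available for water waves. We instead iterate from $t=-\infty$ to high order, in the spirit of Grenier [Gr]. We remove the remaining error by the Nash–Moser theorem, which Lannes [La] used for the local Cauchy problem. This works on an infinite time interval because $\bar W\ne0$ makes the linear growth rates independent of the Sobolev index.

For Theorem 2 we show that any open gap of a nonlocal Hill equation forces instability. A $p$-adic computation shows that infinitely many gaps open at small amplitude. Analytic continuation then reaches large amplitude.

## 2. The Dirichlet–Neumann operator

We use the following standard facts [La, AM, ABZ]. The surface $\eta$ is smooth, has bounded derivatives, and stays away from the bottom.

**(G1)** $G(\eta)$ is symmetric and nonnegative, and $(G\phi,\phi)+\|\phi\|_{L^2}^2\simeq\|\phi\|_{H^{1/2}}^2$. It depends analytically on $\eta\in W^{2,\infty}$ as an operator $H^r\to H^{r-1}$, for $\frac12\le r\le\frac32$.

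**(G2)** Let $\gamma=\big(1+(1+|\nabla\eta|^2)|k|^2-(\nabla\eta\cdot k)^2\big)^{1/2}$, where $k$ is the frequency. Then $G(\eta)-\operatorname{Op}(\gamma)$ is bounded on each $H^r$, with a bound depending on finitely many derivatives of $\eta$. Consequently $[b,G]$ has order $0$ and $[W\cdot\nabla,G]$ has order $1$, for $b,W\in C_b^\infty$.

**(G3)** The derivative of $G(\eta)\psi$ in the direction $\delta\eta=\zeta$ is $-G(\eta)(B\zeta)-\nabla\cdot(V\zeta)$.

We use Hamilton's terminology [Ha]. A map is *tame* if locally $\|\mathcal P(u)\|_n\le C_n(1+\|u\|_{n+n_0})$ for all $n$, with $n_0$ fixed. It is *smooth tame* if it is smooth and all its derivatives are tame. Below, $n_0$ may increase from line to line but never depends on $n$.

**Tameness.** The maps sending $u=(\zeta,\varphi)$ to $F(\bar U+u)$, $B-\bar B$ and $V-\bar V$ are smooth tame near $0$ in $H^\infty(M)$. Since $\bar U$ does not decay, we give the argument.

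Flatten the fluid by $z\mapsto z+(1+z/h)\eta$, with $z/h=0$ in deep water. Laplace's equation becomes $\operatorname{div}(P(\eta)\nabla\Phi)=0$. Let $\mathcal G(\eta)(\varphi,f)$ be the surface flux of the finite-energy solution of
$$\operatorname{div}(P(\eta)\nabla\Phi+f)=0,\qquad \Phi|_{z=0}=\varphi,$$
with no flux through the bottom. By Lax–Milgram, $\mathcal G(\eta):H^{1/2}\times L^2\to H^{-1/2}$ is analytic in $\eta\in W^{1,\infty}$. For $\eta=\bar\eta+\zeta$ we have
$$
G(\eta)(\bar\psi+\varphi)-\bar G\bar\psi=\mathcal G(\eta)\big(\varphi,(P(\eta)-P(\bar\eta))\nabla\bar\Phi\big). \tag{2}
$$
The last argument lies in $L^2$; in deep water this uses the exponential decay of $\nabla\bar\Phi$.

Differentiating the translation invariance of $G$ gives
$$
[\partial^\alpha,G(\eta)]\phi=\sum c_{\alpha_0\dots\alpha_j}\,d^jG(\eta)[\partial^{\alpha_1}\eta,\dots,\partial^{\alpha_j}\eta]\,\partial^{\alpha_0}\phi. \tag{3}
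$$
The sum is over $j\ge1$ and $\alpha_0+\dots+\alpha_j=\alpha$ with $\alpha_1,\dots,\alpha_j\neq0$. The same rule holds for $\mathcal G$ and its derivatives. Apply it to (2), and use Sobolev embedding and interpolation. This gives the tame estimates.

**Linearization.** Let $U(t)$ be any smooth path, not necessarily a solution. By (G3), the equation $v_t=F'(U)v+f$ for $v=(\zeta,\varphi)$ is equivalent to
$$
q_t=\mathcal Aq+\tilde f,\qquad
\mathcal Aq=\big(-\nabla\cdot(W\zeta)+G\phi,\ -W\cdot\nabla\phi-a\zeta\big). \tag{4}
$$
Here $q=(\zeta,\phi)$, $\phi=\varphi-B\zeta$ and $\tilde f=(f_1,f_2-Bf_1)$. Put $X^r=H^r\times H^{r+1/2}$.

**Bloch fibres.** The fibres $G_\xi:H^r(\mathbb T)\to H^{r-1}(\mathbb T)$ of $\bar G$ are norm continuous in $\xi$ for $r\ge\frac12$. This follows from the same variational formulation. In deep water, one replaces the fluid below a horizontal plane by the boundary term $(|D+\xi|\Phi,\Phi)$, which is continuous in $\xi$.

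The operator $L_\xi+\bar W\partial_x$ has order $\frac12$ in the scale $X^r(\mathbb T)$. Hence $\lambda-L_\xi:X^{r+1}(\mathbb T)\to X^r(\mathbb T)$ is Fredholm of index zero, and its kernel consists of smooth functions. Away from eigenvalues, its inverse is continuous in $(\lambda,\xi)$.

## 3. Linear estimates

Let $E^j_\nu$ be the space of $u\in C^j((-\infty,0];H^\infty(M))$ for which all the norms
$$\max_{i\le j}\ \sup_{t\le0}e^{-\nu t}\|\partial_t^iu(t)\|_{H^n},\qquad n\ge0,$$
are finite. Dyadic Fourier decomposition in space shows that it is a tame Fréchet space.

**Lemma 4.** *There is $\Lambda_0$, depending only on $\bar U$ and $M$, with the following property. Let $\mu>0$ and $\Lambda\ge\Lambda_0+1$. For $u$ near $0$ in $E^2_\mu$ and $f\in E^1_\Lambda$, the equation*
$$v_t=F'(\bar U+u)v+f$$
*has a unique solution $v\in E^2_\Lambda$. The map $(u,f)\mapsto v$ is tame and continuous.*

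*Proof.* We work with (4). For small $u$, the coefficient $a$ has a positive lower bound. Thus
$$\mathcal E(q)=(a\zeta,\zeta)+(G\phi,\phi)+\|\phi\|_{L^2}^2\simeq\|q\|_{X^0}^2.$$
In $d\mathcal E/dt$ the two terms $(a\zeta,G\phi)$ cancel. The terms containing $a_t$ and $G_t$ are $O(\mathcal E)$ by (G1). The transport terms are $O(\mathcal E)$ by integration by parts and (G2). Therefore
$$
\frac d{dt}\mathcal E(q)^{1/2}\le\Lambda_0\mathcal E(q)^{1/2}+C\|q_t-\mathcal Aq\|_{X^0}. \tag{5}
$$

We need higher estimates with a rate independent of $n$. For $|\alpha|\le n$, let $k$ be the number of $x$-derivatives in $\partial^\alpha$. Put $b=\bar W^k$ and $D^\alpha=b\,\partial^\alpha$. Then
$$[D^\alpha,\mathcal A]=b[\partial^\alpha,L]+[b,\mathcal A]\partial^\alpha+b[\partial^\alpha,\mathcal A-L].$$
By (G2), up to errors bounded in $X^0$ by $C_n\|q\|_{X^{n-1/2}}$,
$$
b[\partial^\alpha,L]q=-k\bar W'b\,\partial^\alpha q,\qquad
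[b,\mathcal A]\partial^\alpha q=(W\cdot\nabla b)\,\partial^\alpha q.
$$
These cancel to leading order, because $W\cdot\nabla b=k\bar W'b+O(e^{\mu t})$ in $W^{1,\infty}$.

Write $[u]_j=\|u\|_{H^j}+\|u_t\|_{H^j}$. By Leibniz' rule, (3) and interpolation, the third commutator is bounded in $X^0$ by
$$
C_n\sum_{j=1}^n[u]_{j+n_0}\|q\|_{X^{n+1-j}}\le C_n\big([u]_{1+n_0}\|q\|_{X^n}+[u]_{n+1+n_0}\|q\|_{X^0}\big).
$$
Here $[u]_{1+n_0}\le Ce^{\mu t}$.

Since $\bar W\ne0$, the quantity $y_n=\sum_{|\alpha|\le n}\mathcal E(D^\alpha q)^{1/2}$ is equivalent to $\|q\|_{X^n}$. Apply (5) to each $D^\alpha q$, and interpolate $X^{n-1/2}$ between $X^n$ and $X^0$. We obtain
$$
y_n'\le\big(\Lambda_0+\tfrac12+C_ne^{\mu t}\big)y_n+C_n\big(\|\tilde f\|_{X^n}+(1+[u]_{n+n_0})\|q\|_{X^0}\big). \tag{6}
$$

These energy estimates give solvability of the linear Cauchy problem in $X^\infty$ in the usual way, for example by vanishing viscosity. The function $e^{\mu t}$ is integrable on $(-\infty,0]$. So the evolution operator grows at rate at most $\Lambda_0+\frac12$ on every $X^n$, and Duhamel's integral from $-\infty$ converges.

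With $|q|_n=\sup e^{-\Lambda t}\|q\|_{X^n}$, estimates (5) and (6) yield
$$|q|_n\le C_n\big(|\tilde f|_n+(1+\sup_t[u]_{n+n_0})|\tilde f|_0\big).$$
The equation then gives tame bounds for $v_t$ and $v_{tt}$. Uniqueness follows from (5). Continuity follows by applying these bounds to the difference of two solutions. ∎

Taking $u=0$ defines $e^{tL}$ on $X^\infty$ for $t\ge0$.

**Lemma 5.** *If $\nu>\max(\sigma(M),0)$, then $\|e^{tL}\|_{\mathcal H^n\to\mathcal H^n}\le C_ne^{\nu t}$ for all $t\ge0$ and integers $n\ge0$, where $\mathcal H^r=X^{r-1/4}$.*

*Proof.* Put
$$S^{-1}=\operatorname{Op}^{\rm Weyl}\big((\bar\gamma/\bar a)^{1/4}\big)+C\langle D\rangle^{-1}.$$
For large $C$ this self-adjoint elliptic operator is positive and invertible, by Gårding's inequality. The map $q\mapsto v=(S\zeta,S^{-1}\phi)$ identifies $\mathcal H^r$ with $H^r\times H^r$.

By (G2), both $S\bar GS$ and $S^{-1}\bar aS^{-1}$ equal $\Gamma=\operatorname{Op}^{\rm Weyl}(\sqrt{\bar a\bar\gamma})$ modulo order $-\frac12$. Write $-S\partial_x\bar WS^{-1}=K+R$, with $K$ skew-symmetric of order $1$ and $R$ symmetric of order $0$. In the variable $v$,
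$$
L=\begin{pmatrix}K+R&\Gamma\\-\Gamma&K-R\end{pmatrix}\quad\text{modulo order }-\tfrac12 .
$$
This is skew-symmetric plus bounded. So $e^{tL}$ extends to a $C_0$-semigroup on $\mathcal H^0$, and the invariant dense subspace $X^\infty$ is a core.

Choose a symmetric pseudodifferential operator $Q$ of order $-\frac12$ with $Q\Gamma=R$ modulo order $-1$. Let
$$\mathsf E=\begin{pmatrix}1&Q\\Q&1\end{pmatrix}.$$
The symmetric part of $\mathsf EL$ has order $-\frac12$. Indeed, $R$ cancels against $Q\Gamma$ on the diagonal. Off the diagonal, $\Gamma$ cancels and $K$ enters only through $[Q,K]$.

Take the real part of $(\mathsf E(\lambda-L)v,v)$ and interpolate. For $\operatorname{Re}\lambda\ge\nu$ this gives
$$
\|q\|_{\mathcal H^0}\le C_\nu\big(\|(\lambda-L)q\|_{\mathcal H^0}+\|q\|_{\mathcal H^{-1}}\big). \tag{7}
$$

We now remove the last term. Fix a large $R_0$ and distinguish three cases.

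* If $|\lambda|\ge R_0$, it is absorbed, since $|\lambda|\|q\|_{\mathcal H^{-1}}\le\|(\lambda-L)q\|_{\mathcal H^0}+C\|q\|_{\mathcal H^0}$.
* It is also absorbed on the invariant subspace of transverse frequencies $|\ell|>R_0$.
* The remaining pairs $(\lambda,\xi)$, with $\xi$ admissible, form a compact set containing no eigenvalue. There $(\lambda-L_\xi)^{-1}$ is uniformly bounded.

Bloch decomposition now gives $\|q\|_{\mathcal H^0}\le C\|(\lambda-L)q\|_{\mathcal H^0}$ for all $\operatorname{Re}\lambda\ge\nu$. This half-plane therefore contains no boundary point of the spectrum, so it lies in the resolvent set. The Gearhart–Prüss theorem gives the claim for $n=0$.

Finally, $L+\bar W\partial_x$ has order $\frac12$ and $\bar W\ne0$, so
$$\|q\|_{\mathcal H^{n+1}}\simeq\|q\|_{\mathcal H^n}+\|Lq\|_{\mathcal H^n}+\|\partial_yq\|_{\mathcal H^n}.$$
Both $L$ and $\partial_y$ commute with $e^{tL}$. The claim follows by induction. ∎

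**Lemma 6.** *If $0<\mu<\sigma(M)$, then $q_t=Lq$ has a real solution $q\in E^2_\mu$ with $q(0)\ne0$. In particular $\sigma(M)\le\Lambda_0<\infty$.*

*Proof.* Choose an admissible $\xi^0$ and an eigenvector $q_0$ of $L_{\xi^0}$ whose eigenvalue has real part greater than $\mu$. Surround the eigenvalue by a small circle in $\{\operatorname{Re}\lambda>\mu\}$. Define the wave packet
$$
q(t)=\int e^{i(\xi_1x+\ell y)}\,\frac1{2\pi i}\oint e^{\lambda t}(\lambda-L_\xi)^{-1}q_0\,d\lambda\,d\xi .
$$
The outer integral is over a small ball around $\xi^0$ in the noncompact directions of $M$. It is omitted if $M$ is compact.

Parseval's identity gives $q\in E^2_\mu$. It also gives $q(0)\ne0$, because at $t=0$ the contour integral is continuous in $\xi$ and equals $q_0$ at $\xi^0$. Take the real or imaginary part. By (5), such a solution can exist only if $\mu\le\Lambda_0$. ∎

## 4. Proof of Theorem 1

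After increasing $\mu$ if necessary, choose $\nu$ with
$$\mu<\sigma(M)<\nu<2\mu .$$
As in [MRS], this inequality replaces a spectral gap.

Let $\mathcal L=F'(\bar U)$ and $N(u)=F(\bar U+u)-\mathcal Lu$. Undoing the good unknown in Lemma 5 gives
$$\|e^{t\mathcal L}u\|_{H^n}\le C_ne^{\nu t}\|u\|_{H^{n+2}}. \tag{8}$$
Lemma 6 gives a solution $u_1\in E_\mu^2$ of $\partial_tu_1=\mathcal Lu_1$ with $u_1(0)\ne0$. Applying (8) between times $t$ and $0$, we find $c_1>0$ such that
$$\|u_1(t)\|_{H^2}\ge c_1e^{\nu t}\qquad(t\le0). \tag{9}$$

**Approximate solutions.** Set $u_0=0$ and
$$u_{k+1}(t)=u_1(t)+\int_{-\infty}^te^{(t-t')\mathcal L}N(u_k(t'))\,dt'.$$
We need only finitely many iterates. After a time translation they all lie in the neighbourhood where $N$ is smooth tame.

We have $N(0)=0$ and $N'(0)=0$. So if $u_k,u_{k-1}\in E^2_\mu$ and $u_k-u_{k-1}\in E^2_{k\mu}$, then
$$N(u_k)-N(u_{k-1})\in E^2_{(k+1)\mu}.$$
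Since $(k+1)\mu>\nu$ for $k\ge1$, estimate (8) gives $u_{k+1}-u_k\in E^2_{(k+1)\mu}$. By induction, $u_k-u_1\in E^2_{2\mu}$ and
$$r_k:=\partial_tu_k-F(\bar U+u_k)=N(u_{k-1})-N(u_k)\in E^1_{(k+1)\mu}.$$
Fix $k\ge1$ with $\Lambda:=(k+1)\mu\ge\Lambda_0+1$.

**Exact solution.** Define, near the origin,
$$
\mathcal P:E^2_\mu\times E^2_\Lambda\to E^2_\mu\times E^1_\Lambda,\qquad
\mathcal P(v,w)=\big(v,\ w_t-F(\bar U+v+w)+F(\bar U+v)\big).
$$
The difference of the two $F$ terms is $\int_0^1F'(\bar U+v+\vartheta w)w\,d\vartheta$. So $\mathcal P$ is smooth tame, by Section 2. Its derivative is triangular. By Lemma 4 it is invertible near the origin, with a tame continuous family of inverses.

The Nash–Moser theorem [Ha, Theorems II.3.1.1 and III.1.1.1] states that such a map is locally invertible. Thus the image of $\mathcal P$ contains a neighbourhood of $0$.

As $T\to\infty$, the pair $(u_k(\cdot-T),-r_k(\cdot-T))$ tends to $0$ in every norm of $E^2_\mu\times E^1_\Lambda$. For large $T$ it therefore equals $\mathcal P(v,w)$ for some $(v,w)$. With $u=v+w\in E^2_\mu$, the function $U=\bar U+u$ solves (1). It is smooth in time by the equation. Moreover,
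$$u(t)=u_1(t-T)+O(e^{2\mu t})\quad\text{in every }H^n.$$
By (9) and $\nu<2\mu$, we have $u\not\equiv0$.

**Separation from the wave.** Write $u=(\zeta,\varphi)$. Suppose $\zeta\equiv0$. Then (1) gives $\bar G\varphi=0$, hence $\nabla\varphi=0$, and hence $\varphi_t=0$. This forces $u\equiv0$, a contradiction. Since $\zeta\to0$ as $t\to-\infty$, there is therefore a time at which $\zeta_t\ne0$. Translate it to $t=0$.

Suppose $d(U(0))=0$, and take a minimizing sequence $\theta_j$. Then $\nabla\theta_j\to0$ uniformly. Modulo $2\pi$, a subsequence converges locally uniformly to a constant. So $Z(0)$ is a translate of $\bar Z$, which gives $F(U(0))=0$. This contradicts $\zeta_t(0)\ne0$. ∎

## 5. Open gaps force instability

Write $G_\ell=G_{(0,\ell)}$ for $\ell>0$. It is a real operator, and
$$(G_\ell\phi,\phi)=\min_\Phi\int\big(|\nabla_{x,z}\Phi|^2+\ell^2\Phi^2\big)\,dx\,dz.$$
The integral is over one period of the fluid, and $\Phi$ ranges over periodic extensions of $\phi$. In particular,
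$$\partial_\ell(G_\ell\phi,\phi)=2\ell\int\Phi^2>0\qquad(\phi\ne0). \tag{10}$$

Let $\chi=\bar W^2/\bar a>0$. Consider the nonlocal Hill operator on $\mathbb T$,
$$A_\ell=-\partial_x\chi\partial_x-G_\ell.$$
It is self-adjoint and bounded below, with compact resolvent. The next lemma is a degree-theoretic relative of the criterion in [RT2].

**Lemma 7.** *If $\dim\ker A_{\ell_0}=1$ for some $\ell_0>0$, then $L_{(0,\ell)}$ has a positive eigenvalue for some $\ell>0$.*

*Proof.* Eliminating $\zeta$ shows that $\lambda$ is an eigenvalue of $L_{(0,\ell)}$ exactly when
$$T(\lambda,\ell)=-(\lambda+\partial_x\circ\bar W)\,\bar a^{-1}(\lambda+\bar W\partial_x)-G_\ell$$
has a kernel. Note that $T(0,\ell)=A_\ell$.

Let $H=1-\partial_x\chi\partial_x$. For real $\lambda$, the operators $H^{-1/2}T(\lambda,\ell)H^{-1/2}$ form a continuous family of compact perturbations of the identity on real $L^2$. The Leray–Schauder index is constant along any path on which they are invertible. At $\lambda=0$ it equals $(-1)^{n(\ell)}$, where $n(\ell)$ counts the negative eigenvalues of $A_\ell$.

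By (10), there are $0<\ell_-<\ell_0<\ell_+$ with $A_{\ell_\pm}$ invertible and $n(\ell_+)=n(\ell_-)+1$. Choose $\lambda_*>\max(0,\sigma(\mathbb R^2))$, which is possible by Lemma 6. Then $T$ must be singular somewhere on the polygonal path
$$(0,\ell_-)\to(\lambda_*,\ell_-)\to(\lambda_*,\ell_+)\to(0,\ell_+).$$
It is invertible at the two ends and on the middle segment. Hence $T(\lambda,\ell_-)$ or $T(\lambda,\ell_+)$ is singular for some $\lambda>0$. ∎

On a Stokes branch, $A_\ell$ preserves even and odd functions. We label these classes $+$ and $-$.

**Lemma 8.** *Fix a Stokes branch and $s_*<s_\infty$. For every sufficiently large integer $m$ there are continuous functions $\ell_m^\pm:[0,s_*]\to(0,\infty)$, analytic in each local analytic parameter, with the following properties.*

* *At $\ell=\ell_m^\pm(s)$, the kernel of $A_\ell$ in the class $\pm$ is one-dimensional. At $s=0$ it is spanned by $\cos mx$ or $\sin mx$, respectively.*
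* *If $\ell_m^+(s)\ne\ell_m^-(s)$, then the full kernel at $\ell_m^+(s)$ is one-dimensional.*

*Proof.* All constants are uniform in $s\in[0,s_*]$. Put $\rho=(1+\bar\eta'^2)^{1/2}$. By (G2) and Bloch decomposition, $G_\ell$ differs from $\operatorname{Op}(\sqrt{1+k^2+\rho^2\ell^2})$ by an operator bounded on $L^2$, uniformly in $\ell$. Also
$$\sqrt{1+k^2+\rho^2\ell^2}-\rho\ell=\frac{1+k^2}{\ell}\cdot\frac{\ell}{\sqrt{1+k^2+\rho^2\ell^2}+\rho\ell}.$$
The last factor and all its $x$-derivatives are uniformly bounded. Therefore
$$
\Big|(G_\ell\phi,\phi)-\ell\int\rho\phi^2\Big|\le C\int\rho\phi^2+\frac C\ell\int\chi\phi'^2\qquad(\ell\ge1). \tag{11}
$$
We may assume $C\ge1$.

Let $\alpha_m^\pm(\ell)$ and $\beta_m^\pm$ be the eigenvalues of $\rho^{-1}A_\ell$ and $-\rho^{-1}\partial_x\chi\partial_x$ in the two classes. List them in increasing order, starting with $m=0$ for $+$ and $m=1$ for $-$. The classical Neumann and Dirichlet asymptotics on $(0,\pi)$ give
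$$\beta_m^\pm=\beta m^2+O(1),\qquad\beta=\Big(\frac1\pi\int_0^\pi\sqrt{\rho/\chi}\Big)^{-2}.$$
By (11) and min–max,
$$|\alpha_m^\pm(\ell)-\beta_m^\pm+\ell|\le C(1+\beta_m^\pm/\ell)\qquad(\ell\ge2C).$$

For large $m$, the function $\alpha_m^\pm$ is thus positive at $\ell=2C$ and tends to $-\infty$. It is strictly decreasing by (10). Let $\ell_m^\pm$ be its unique zero. The last inequality gives $\beta_m^\pm\le3\ell_m^\pm$, and then
$$\ell_m^\pm=\beta m^2+O(1).$$

So for large $m$, both numbers $\ell_m^\pm$ lie strictly above both $\ell_{m-1}^\pm$ and strictly below both $\ell_{m+1}^\pm$. This proves the statements about kernel dimensions. Analyticity follows from perturbation theory for a simple eigenvalue, (10), and the implicit function theorem.

At $s=0$, the operator $A_\ell$ is the Fourier multiplier
$$
d_k=k^2\tanh h_0-\kappa_k\tanh(h_0\kappa_k),\qquad\kappa_k=\sqrt{k^2+\ell^2}. \tag{12}
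$$
Here we used $c_0^2=\tanh h_0$, with $\tanh\infty=1$. By the variational formula, $\kappa\tanh(h_0\kappa)$ is a minimum of affine functions of $\kappa^2$. So $d_k$ is convex in $k^2$. It is negative at $k=0$, and hence changes sign exactly once for $k>0$. Counting negative eigenvalues shows that the sign change is at $k=m$ when $\ell=\ell_m^\pm(0)$. ∎

## 6. Infinitely many gaps are open

We show that $\ell_m^+\not\equiv\ell_m^-$ near $s=0$ for infinitely many $m$. As in [BCMV], we track the highest harmonic at each order in the amplitude.

### 6.1 Reduction to one number

Let $\mathcal R$ be the ring of formal series $f=\sum_{n\ge0}s^nf_n(x)$, where $f_n$ is a trigonometric polynomial of degree at most $n$. Define
$$\tau f=\sum_{n\ge0}\hat f_n(n)\,w^n\in\mathbb C[[w]].$$
Then $\tau$ is a ring homomorphism, and $\tau\partial_x=iw\partial_w\tau$.

We use the Craig–Sulem expansion of $G_\ell(\eta)$, $\ell\ge0$, at $\eta=0$ [La]. Its term of degree $n$ is a finite sum of compositions of $n$ multiplications by $\eta$ with Fourier multipliers. These multipliers are polynomials in $k$, $\ell$ and $\kappa_k\tanh(h\kappa_k)$, and the polynomials do not depend on the depth.

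At order $s^n$ in the steady equations, the $k$-th Fourier coefficient of $(\bar\eta_n,\bar\psi_n)$ solves a linear system whose right side involves only lower orders. Its determinant is
$$|k|\tanh(h_0|k|)-k^2\tanh h_0,$$
which is nonzero for $|k|\ge2$. Induction gives $\bar\eta,\bar\psi\in\mathcal R$. It also shows that $\tau\bar\eta=w+\cdots$ and $\tau\bar\psi$ depend only on $h_0$. Their coefficients are analytic in $h_0\in(0,\infty)$ and continuous at $h_0=\infty$. The same then holds for $\bar B,\bar V,\bar a,\chi$.

Fix an integer $m\ge2$. Let $\ell_0>0$ be the value of $\ell$ for which $d_m=0$ in (12). It too is analytic in $h_0$ and continuous at $\infty$. As shown above, $d_k\ne0$ for $k\ne\pm m$.

For any power series $\ell(s)=\ell_0+O(s)$, the operator $A=A_{\ell(s)}$ preserves each space $e^{ikx}\mathcal R$. It induces an operator $\hat A$ on formal Laurent series by
$$\hat A(w^k\tau f)=w^k\,\tau\big(e^{-ikx}A(e^{ikx}f)\big).$$
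This operator depends only on $m$ and $h_0$. It is triangular: $\hat Aw^k=d_kw^k+O(w^{k+1})$.

Starting from $w^{-m}$, we can therefore solve uniquely for the coefficients of $w^{1-m},\dots,w^{m-1}$ so that
$$\hat A(w^{-m}+\cdots)=D_m(h_0)\,w^m+O(w^{m+1}).$$
Higher coefficients do not affect $D_m$, because $d_m=0$. The function $D_m$ is analytic on $(0,\infty)$ and continuous at $\infty$.

**Lemma 9.** *In Lemma 8, if $\ell_m^+\equiv\ell_m^-$ near $s=0$, then $D_m(h_0)=0$.*

*Proof.* Let $\ell(s)$ be the common value. The kernel of $A$ has an analytic basis $\cos mx+O(s)$, $\sin mx+O(s)$. So it contains an analytic family $\phi=\sum s^n\phi_n$ with $\hat\phi(-m)=1$ and $\hat\phi(m)=0$.

The coefficient of $s^j$ in $A$ shifts frequencies by at most $j$. Since $d_k\ne0$ for $k\ne\pm m$, induction shows that $\phi_n$ has frequencies in $[-m-n,-m+n]$. Thus $\phi\in e^{-imx}\mathcal R$, and $\hat A$ annihilates $w^{-m}\tau(e^{imx}\phi)=w^{-m}+\cdots$. ∎

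### 6.2 An explicit recursion in deep water

Let $h_0=\infty$. Then $c_0=1$, $\ell_0^2=m^4-m^2$, and
$$\kappa_k=\sqrt{k^2+m^4-m^2}.$$

The function $\bar V-i\bar B$ is the trace of a bounded periodic holomorphic function of $x+iz$. By Cauchy's theorem,
$$\int_0^{2\pi}(\bar V-i\bar B)\,e^{-inx+n\bar\eta}(1+i\bar\eta')\,dx=0\qquad(n\ge1).$$
Taking the coefficient of $s^n$ for $n=1,2,\dots$ in turn gives $\tau(\bar V-i\bar B)=0$. In particular $\tau(\bar V^2+\bar B^2)=0$.

The steady equations can be written as
$$\bar B=\bar W\bar\eta',\qquad c\bar V-\tfrac12(\bar V^2+\bar B^2)=\bar\eta.$$
Put $Y=\tau\bar\eta$. The second equation gives $\tau\bar V=Y$, so $\tau\bar B=-iY$ and $\tau\bar W=Y-1$. The first becomes $wY_w=Y/(1-Y)$. Hence
$$w=Ye^{-Y}.$$
As a check, $Y=w+w^2+\frac32w^3+\cdots$ reproduces Stokes' coefficients $1,\frac12,\frac38$ for the amplitude $2s$.

We now use $Y$ as the variable and write $\Theta=Y\partial_Y$. Then $\partial_x$ becomes $i(1-Y)^{-1}\Theta$. It follows that $\tau\bar a=1-Y$ and $\tau\chi=1-Y$. So $-\partial_x\chi\partial_x$ becomes $(1-Y)^{-1}\Theta^2$.

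The harmonic functions $e^{ikx+i\ell y+\kappa_kz}$ give the exact identity
$$G_\ell\,e^{ikx+\kappa_k\bar\eta}=(\kappa_k-ik\bar\eta')\,e^{ikx+\kappa_k\bar\eta}.$$
We therefore use the triangular basis
$$e_k=w^ke^{\kappa_kY}=Y^ke^{b_kY},\qquad b_k=\kappa_k-k.$$
On $e_k$, the operator induced by $G_\ell$ is multiplication by $\kappa_k+kY/(1-Y)$. Hence
$$(1-Y)\hat Ae_k=(\Theta^2-\kappa_k+b_kY)e_k=\sum_{n\ge k}J_{n,k}Y^n,$$
where
$$J_{n,k}=\frac{b_k^{\,n-k}}{(n-k)!}\,\big(n^2+n-k-\kappa_k\big). \tag{13}$$

Thus $D_m(\infty)$ is given by the finite recursion
$$
t_{-m}=1,\qquad J_{n,n}t_n=-\sum_{k=-m}^{n-1}J_{n,k}t_k\quad(|n|<m),\qquad
D_m(\infty)=\sum_{k=-m}^{m-1}J_{m,k}t_k. \tag{14}
$$

### 6.3 Nonvanishing

**Lemma 10.** *If $p=2m-1$ is a prime and $p\equiv\pm5\pmod{12}$, then $D_m(\infty)\ne0$.*

*Proof.* The integer $\kappa_{m-1}^2=m^4-p$ lies strictly between $(m^2-1)^2$ and $m^4$. So $\kappa_{m-1}$ is irrational. By Hensel's lemma, $m^4-p$ has a square root in $\mathbb Z_p$ congruent to $-m^2$. Embed the number field generated by the $\kappa_k$, $|k|\le m$, into $\overline{\mathbb Q}_p$, sending $\kappa_{m-1}$ to this root.

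All $\kappa_k$ are integral. Congruences below are modulo the maximal ideal. We have
$$m\equiv\tfrac12,\qquad\kappa_{\pm(m-1)}\equiv-\tfrac14,\qquad b_{-m}=m^2+m\equiv\tfrac34,\qquad b_{1-m}\equiv-\tfrac34 .$$

*The diagonal entries $J_{k,k}=k^2-\kappa_k$ with $|k|<m$ are units.* For $|k|=m-1$ we have $J_{k,k}\equiv\frac12$. For $|k|\le m-2$ use
$$(k^2-\kappa_k)(k^2+\kappa_k)=(k-m)(k+m)(k^2+m^2-1).$$
The first two factors on the right are nonzero integers of absolute value less than $p$. The third is congruent to $k^2-\frac34$. This is nonzero because $3$ is a quadratic nonresidue when $p\equiv\pm5\pmod{12}$.

*Only two entries in (14) can fail to be integral.* The factorial in (13) is a unit unless $n-k\ge p$. This leaves three entries:
$$
J_{m-1,-m}=0,\qquad J_{m,-m}=\frac{b_{-m}^{\,p+1}}{p!},\qquad
J_{m,1-m}=\frac{b_{1-m}^{\,p}}{p!}\,(m^2+p-\kappa_{m-1}).
$$
The first vanishes because $(m-1)^2+p-m^2=0$.

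The other two lie in the last row, so all the $t_k$ in (14) are integral. Moreover,
$$t_{1-m}=-\frac{b_{-m}(1-p)}{J_{1-m,1-m}}\equiv-\frac32 .$$
Multiply the last formula of (14) by $p!$ and use Fermat's little theorem. We obtain
$$
p!\,D_m(\infty)\equiv\Big(\frac34\Big)^2+\Big(-\frac34\Big)\cdot\frac12\cdot\Big(-\frac32\Big)=\frac98\not\equiv0. \qquad∎
$$

## 7. Proofs of Theorem 2 and Corollary 3

**Proof of Theorem 2.** By Dirichlet's theorem, infinitely many $m$ satisfy the hypothesis of Lemma 10. For each of them, the analytic function $D_m$ has a nonzero limit at $\infty$. So it has at most countably many zeros. Let $\mathcal N$ be the union of these zero sets.

Take a branch from $h_0\notin\mathcal N$ and fix $s_*<s_\infty$. Choose such an $m$ large enough for Lemma 8. By Lemma 9, the gap $\ell_m^+-\ell_m^-$ does not vanish identically near $0$.

By local analyticity, the set of parameters near which the gap vanishes identically is open and closed in $[0,s_*]$. It is therefore empty. So the zeros of the gap are isolated, and there are finitely many. At every other parameter, Lemmas 8 and 7 give a positive eigenvalue. ∎

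**Proof of Corollary 3.** Consider waves of sufficiently small nonzero amplitude. For $h<\infty$, the main theorem of [JRSY] gives $\sigma(\mathbb R^2)>0$. For $h_*<h\le\infty$, the operator $L_{(\xi_1,0)}$ has an eigenvalue of positive real part for all small $\xi_1>0$ [BM, NS, BMV]. Theorem 1 now gives parts 1 and 2.

For part 3, [BDT] constructs a global curve of smooth symmetric deep-water waves. It bifurcates from flat water, the relative speed at the crest tends to zero along it, and it has local analytic parametrizations with values in a Sobolev space.

Joint analyticity in $(s,x)$ follows from Angenent's parameter trick. The steady equation in conformal variables is analytic, Fredholm and translation invariant. By Lyapunov–Schmidt reduction, nearby solutions are analytic functions of finitely many of their Fourier coefficients. Apply this to the translates of the waves and evaluate at a point. This gives joint analyticity in the conformal variable, and the change to $x$ preserves it.

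The curve is thus a Stokes branch from $h_0=\infty$. Theorems 2 and 1 apply, with $M=\mathbb R^2$ or $M=\mathbb T\times\mathbb R/(2\pi/\ell)\mathbb Z$. ∎
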